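\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\WR}{\mathrm{WR}}
\newcommand{\bWR}{\underline{\mathrm{WR}}}
\newcommand{\SWS}{\Sigma{\wedge}\Sigma}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\title{Debordering Waring Rank with Polynomially Many Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every fixed $\epsilon>0$, a degree-$d$ form of border Waring rank $r$ is an exact sum of $\poly(r,d)$ powers of polynomials of degree $O((\log r)^{1+\epsilon})$, each of which has an algebraic branching program of size $\poly(r)$. Forbes's conjecture on Waring rank asks for the same statement with polynomials of degree one. It follows that such a form, in $n$ variables, has circuits of polynomial size and depth $O(\log\log r)$, formulas of size
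\[
\poly(n,d)\cdot r^{O(\log\log r)},
\]
and depth-$3$ circuits of size $\poly(n,d)\cdot r^{O(\log r)}$. The published bounds were $n(rd)^{O(\log d)}$ for formulas, and exponential in $\sqrt{\min(r,d)}$ for depth $3$. The proof uses only the dimension of the partial derivatives, and it also applies to commutative read-once oblivious branching programs.
\end{abstract}

\section{Introduction}

The closure $\overline{\mathcal C}$ of a class $\mathcal C$ of algebraic circuits consists of the polynomials that circuits from $\mathcal C$ approximate arbitrarily well. To \emph{deborder} $\mathcal C$ is to compute these limits exactly, at a small cost in size, in a model as close to $\mathcal C$ as possible.

The simplest class for which this problem is open is that of depth-$3$ powering circuits, $\SWS$. Such a circuit writes a form of degree $d$ as
\[
f=\ell_1^d+\dots+\ell_r^d
\]
with linear forms $\ell_i$. The least possible $r$ is the \emph{Waring rank} $\WR(f)$. The least $r$ for which $f$ is a limit of such sums is the \emph{border Waring rank} $\bWR(f)$.

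Forbes \cite{For16} conjectured that $\overline{\SWS}=\SWS$, that is, that border Waring rank $r$ implies Waring rank $\poly(r,d)$. Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL24} proved the bound $d\cdot 4^r$, and Shpilka \cite{Shp25} lowered it to $d\cdot r^{10\sqrt r}$. Dutta and Lysikov \cite[Open question 4]{DL25} ask for $\poly(d)\cdot r^{O(\log r)}$.

A polynomial bound is known when the target is a much stronger model. By Nisan's characterization \cite{Nis91}, a form of border Waring rank $r$ has an algebraic branching program of size $O(rd)$ \cite{For16,BDI21}, and it also has a commutative read-once oblivious branching program of polynomial size \cite{BT24}. General depth reduction then gives circuits of depth $O(\log d)$, formulas of size $n(rd)^{O(\log d)}$, and depth-$3$ circuits of size $n(rd)^{O(\sqrt d)}$ \cite{GKKS16}. Already for $d=r$, these results leave a superpolynomial overhead $r^{\log r}$ for formulas, and an overhead exponential in $\sqrt r$ for depth $3$.

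We obtain a polynomial bound for sums of powers, provided that the linear forms are replaced by polynomials of nearly logarithmic degree. Logarithms are to base $2$, and throughout $r\ge4$.

\begin{theorem}\label{thm:main}
Fix $0<\epsilon\le1$, and let $f\in\C[x_1,\dots,x_n]$ be a form of degree $d$ with $\bWR(f)\le r$. Then
\[
f=\sum_{i=1}^{N}h_i^{e_i},\qquad N\le d^6\cdot r^{O(1)},\qquad \deg h_i=O\bigl((\log r)^{1+\epsilon}\bigr),
\]
where $1\le e_i\le d+1$ and each $h_i$ has an algebraic branching program of size $r^{O(1)}$. The implied constants depend only on $\epsilon$.
\end{theorem}

No such statement holds for general branching programs: the monomial $x_1\cdots x_d$ needs $2^{\Omega(d/j)}$ powers of polynomials of degree $j$ \cite{Kay12}. Theorem~\ref{thm:main} says that, outside a single layer of powering gates, the degree of $f$ is effectively polylogarithmic in $r$. This has the following consequences. Gates have unbounded fan-in, and the size of a circuit or formula is its number of wires.

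\begin{theorem}\label{thm:circuits}
Let $f\in\C[x_1,\dots,x_n]$ be a form of degree $d$ with $\bWR(f)\le r$. Then $f$ is computed exactly by
\begin{enumerate}
\item a circuit of size $\poly(n,d,r)$ and depth $O(\log\log r)$;
\item a formula of size $\poly(n,d)\cdot r^{O(\log\log r)}$;
\item for every fixed $\Delta\ge1$, a formula of product-depth $\Delta$ and size $\poly(n,d)\cdot r^{O((\log r)^{1/\Delta})}$.
\end{enumerate}
In particular, $f$ has a $\Sigma\Pi\Sigma$ circuit of size $\poly(n,d)\cdot r^{O(\log r)}$.
\end{theorem}

The last bound is the one requested in \cite{DL25}, with product gates in place of powering gates.

Both theorems are proved under the weaker hypothesis that the partial derivatives of $f$ of each order span a space of dimension at most $r$. For this larger class, polynomial-size hitting sets were found recently \cite{BLMSSS26}; that paper also records the problem of representing such polynomials by small sums of powers of linear forms. The weaker hypothesis lets us treat commutative read-once oblivious branching programs (ROABPs) as well. For these, the standard simulation by formulas costs $w^{O(\log n)}$ at width $w$.

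\begin{theorem}\label{thm:roabp}
A commutative ROABP in $n$ variables, of width $w\ge2$ and individual degree $\delta$, can be simulated by a circuit of size $\poly(n,\delta,w)$ and depth $O(1+\log\log w)$, and by a formula of size $\poly(n,\delta)\cdot w^{O(1+\log\log w)}$.
\end{theorem}

We do not settle Forbes's conjecture, and we give no new bound on $\WR(f)$ itself: the $h_i$ in Theorem~\ref{thm:main} are not linear. The theorem also has no content when $d=O(\log r)$.

The proof is short. We write $f(x)=\lambda(a(x)^d)$, where $a(x)$ is the general linear element of the apolar algebra of $f$. The main step shows that $a(x)$ satisfies a monic equation of polylogarithmic degree over a subalgebra with fewer than $\log r$ generators, and that the coefficients of this equation are \emph{polynomials} in $x$. So the powers of $a(x)$ obey a short linear recurrence over that subalgebra. An algebra with so few generators can be simulated by polynomially many point evaluations, and each evaluation turns the recurrence into a scalar one.

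Several ingredients have precedents. Treating a few variables by brute force, separately from the rest, is the strategy of \cite{Shp25}. Reductions to $O(\log r)$ variables are familiar from identity testing for this class \cite{FSS14,FGS18}. The dimension count that starts the main step is the one in the Eakin--Sathaye theorem on reductions of ideals \cite{ES76}. Turning a pointwise identity into a polynomial identity by Taylor expansion is in the spirit of \cite{EGOW18,GMOW19}. For further background on debordering see the survey \cite{DL25}.

\section{Preliminaries}

We work over $\C$ and write $x=(x_1,\dots,x_n)$. For a polynomial or power series $g$ in $x$, its homogeneous component of degree $m$ is $\Hom_m(g)$. We use the usual interpolation: if $\deg g<D$, then any sum of homogeneous components of $g$ is a linear combination of $D$ rescalings $g(\tau x)$, $\tau\in\C$.

\subsection{The apolar algebra and branching programs}

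\begin{definition}[Catalecticant rank]
For a form $f$, let $\cat(f)$ be the maximum, over $m\ge0$, of the dimension of the span of the partial derivatives of $f$ of order $m$.
\end{definition}

The derivatives of order $m$ of $\sum_{i\le r}\ell_i^d$ lie in the span of the $\ell_i^{d-m}$. Moreover, $\cat(f)\le r$ is expressed by the vanishing of minors, so it is a closed condition. Hence
\begin{equation}\label{eq:cat}
\cat(f)\le\bWR(f).
\end{equation}

\begin{lemma}[Apolar algebra]\label{lem:apolar}
Let $f\ne0$ be a form of degree $d$ with $\cat(f)\le r$. There are a graded commutative algebra $A=A_0\oplus\dots\oplus A_d$ with $A_0=\C$ and $\dim A_m\le r$ for all $m$, a linear map $x\mapsto a(x)\in A_1$, and a linear functional $\lambda$ on $A$, such that
\[
f(x)=\lambda\bigl(a(x)^d\bigr).
\]
\end{lemma}

\begin{proof}
Let $A$ be the quotient of $\C[\partial_1,\dots,\partial_n]$ by the ideal of operators that annihilate $f$. Then $A_m$ is isomorphic to the span of the derivatives of order $m$. Take $a(x)=\sum_i x_i\partial_i$ and $\lambda(g)=(gf)(0)/d!$.
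\end{proof}

We often abbreviate $a(x)$ to $a$, an element of $A[x]$, and we set $A_m=0$ for $m>d$.

\begin{definition}[Branching program]
An \emph{algebraic branching program} (ABP) is a layered directed graph with a single vertex, the source, in layer $0$. Edges go from each layer to the next and are labelled by linear forms in $x$. The polynomial at a vertex is the sum, over all paths from the source to it, of the product of the labels. The ABP \emph{computes} every linear combination of the polynomials at its vertices. Its size is the number of vertices.
\end{definition}

If an ABP of size $S$ computes $h$, then for $m\ge1$ the form $\Hom_m(h)$ is an entry of a product of $m$ matrices of linear forms, each with at most $S$ rows and columns. Rescaling $x$ does not change the size of an ABP. We need only one way of extending a program.

\begin{lemma}\label{lem:extend}
Let $A$ and $a$ be as in Lemma~\ref{lem:apolar}, let $w\in A$ be homogeneous, and let $l\ge0$. Suppose that an ABP computes a form $g$. After adding at most $lr$ vertices, it computes $g\cdot\varphi(w\,a^l)$ for every linear functional $\varphi$ on $A$.
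\end{lemma}

\begin{proof}
The form $g$ is a linear combination of the polynomials in one layer. For $u=1,\dots,l$, add one vertex for each coordinate of $g\,w\,a^u\in A_{\deg w+u}[x]$. Each such coordinate is a sum of coordinates of $g\,w\,a^{u-1}$ multiplied by linear forms.
\end{proof}

\subsection{Facts from commutative algebra}

Let $\cO$ be the local ring of $\C^k$ at the origin, and let $J\subset\cO$ be a proper ideal of finite colength $\dim_\C\cO/J$. Write $e(J)$ for its Hilbert--Samuel multiplicity and $\overline J$ for its integral closure. The following facts are classical.

\begin{fact}[Lech \cite{Lec60}]\label{fact:lech}
$e(J)\le k!\cdot\dim\cO/J$.
\end{fact}

\begin{fact}[Brian\c con--Skoda \cite{BS74,LS81}]\label{fact:BS}
$\overline{J^k}\subseteq J$.
\end{fact}

\begin{fact}[Minimal reductions; {\cite[Chapters 8 and 11]{HS06}}]\label{fact:reduction}
$J$ contains an ideal $\mathfrak q$ that is generated by a regular sequence of length $k$ and has colength $e(J)$.
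\end{fact}

\begin{fact}[Rees valuations; {\cite[\S9.6]{Laz04}, \cite[\S4.3]{Ful98}}]\label{fact:rees}
Let $Y$ be the normalized blow-up of $J$, and write $J\cO_Y=\cO_Y(-F)$ with $F=\sum_i q_iF_i$, where the $F_i$ are distinct prime divisors. Then $h\in\overline{J^m}$ if and only if $\ord_{F_i}h\ge mq_i$ for all $i$. Moreover,
\[
e(J)=\sum_i q_i\cdot\bigl(\cO_Y(-F)^{k-1}\cdot F_i\bigr).
\]
The line bundle $\cO_Y(-F)$ is ample on each $F_i$, so each intersection number is a positive integer and $q_i\le e(J)$.
\end{fact}

\section{Debordering by a short recurrence}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:circuits} and~\ref{thm:roabp}. We begin with the recurrence. Let $t=(t_1,\dots,t_k)$ be a second set of variables.

\begin{lemma}[Short recurrence]\label{lem:recurrence}
Let $A$ and $a$ be as in Lemma~\ref{lem:apolar}, and let $j,k\ge1$ satisfy
\begin{equation}\label{eq:jk}
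\binom{j+k-1}{j}>r .
\end{equation}
Then there are $\bb=(b_1,\dots,b_k)\in A_1^k$ and polynomials $E_1,\dots,E_j\in\C[x,t]$, where $E_m$ is homogeneous of degree $m$ in $x$ and homogeneous of degree $m$ in $t$, such that
\begin{equation}\label{eq:recurrence}
a^j=\sum_{m=1}^{j}E_m(x,\bb)\,a^{j-m}\qquad\text{in }A[x].
\end{equation}
Furthermore, one ABP of size $O(j^3r^2)$ computes $E_m(x,\eta)$ for all $m$ and all $\eta\in\C^k$.
\end{lemma}

It is essential that $\bb$ does not depend on $x$ and that the $E_m$ are polynomials in $x$. A dimension count alone gives an equation whose coefficients are rational functions of $x$ of large degree. We obtain \eqref{eq:recurrence} as one Taylor coefficient of such an equation.

\begin{proof}
For $\bb\in A_1^k$, consider the evaluation map
\[
\mathrm{ev}_{\bb}\colon\C[t]_j\to A_j,\qquad G\mapsto G(\bb).
\]
Choose $\bb$ so that the rank $\rho$ of this map is as large as possible. We have $\rho\le r$, so by \eqref{eq:jk} the kernel contains a form $G\ne0$. Replacing $\bb$ by $M^{-1}\bb$, with $M\in\mathrm{GL}_k(\C)$, keeps the image of the map and replaces $G(t)$ by $G(Mt)$. We may therefore assume that the monomial $\mu_0=t_1^j$ appears in $G$. Then $\mu_0(\bb)$ is a linear combination of the values of the other monomials. So there are monomials $\mu_1,\dots,\mu_\rho$ of degree $j$, all different from $\mu_0$, whose values at $\bb$ form a basis of the image. Fix a linear map $\pi\colon A_j\to\C^\rho$ that sends $\mu_1(\bb),\dots,\mu_\rho(\bb)$ to the standard basis.

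Now move the first element of the tuple, setting
\[
\bb(x)=(b_1+a(x),\,b_2,\dots,b_k).
\]
Let $\Phi(x)$ be the $\rho\times\rho$ matrix with columns $\pi(\mu_i(\bb(x)))$, $1\le i\le\rho$. Its entries are polynomials, and $\Phi(0)=I$. At every point $x\in\C^n$ with $\det\Phi(x)\ne0$, the elements $\mu_1(\bb(x)),\dots,\mu_\rho(\bb(x))$ are linearly independent. By the maximality of $\rho$, they span the image of $\mathrm{ev}_{\bb(x)}$. Hence
\begin{equation}\label{eq:rational}
\mu_0(\bb(x))=\sum_{i=1}^{\rho}c_i(x)\,\mu_i(\bb(x)),
\qquad\text{where }c(x)=\Phi(x)^{-1}\pi\bigl(\mu_0(\bb(x))\bigr).
\end{equation}
The $c_i$ are rational functions that are regular at $0$, so \eqref{eq:rational} also holds in $A[[x]]$.

Put $c_{i,m}=\Hom_m(c_i)$ and $\mu_i^{(l)}=\frac1{l!}\partial_{t_1}^l\mu_i$, a form in $t$ of degree $j-l$. Taylor's formula gives $\mu_i(\bb(x))=\sum_l\mu_i^{(l)}(\bb)\,a^l$, and $a^l$ is homogeneous of degree $l$ in $x$. For $u\le j$, the component of degree $u$ in $x$ of \eqref{eq:rational} is therefore
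\begin{equation}\label{eq:component}
\mu_0^{(u)}(\bb)\,a^u=\sum_{m=0}^{u}\sum_{i=1}^{\rho}c_{i,m}(x)\,\mu_i^{(u-m)}(\bb)\,a^{u-m}.
\end{equation}
Take $u=j$. Since $\mu_0^{(j)}=1$, the left side is $a^j$. Since $\mu_i^{(j)}=0$ for $i\ge1$, the terms with $m=0$ on the right vanish. This is \eqref{eq:recurrence}, with
\[
E_m(x,t)=\sum_{i=1}^{\rho}c_{i,m}(x)\,\mu_i^{(j-m)}(t).
\]

It remains to build the ABP. Apply $\pi$ to \eqref{eq:component}. The terms with $m=u$ contribute exactly the vector $(c_{i,u})_i$, so
\[
(c_{1,u},\dots,c_{\rho,u})=\pi\bigl(\mu_0^{(u)}(\bb)\,a^u\bigr)-\sum_{m=0}^{u-1}\sum_{i=1}^{\rho}c_{i,m}\cdot\pi\bigl(\mu_i^{(u-m)}(\bb)\,a^{u-m}\bigr).
\]
We compute these vectors for $u=0,1,\dots,j$ in turn, using Lemma~\ref{lem:extend} once for each term on the right. There are $O(j^2r)$ terms in total, and each adds at most $jr$ vertices. Every $E_m(x,\eta)$ is a linear combination of the $c_{i,m}$.
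\end{proof}

\begin{remark}
Condition \eqref{eq:jk} is nearly necessary. Let $A=\C[z_1,\dots,z_{k+1}]/(z)^{j+1}$ and $a=\sum_ix_iz_i$, so that $r=\binom{j+k}{j}$. Any $k$ linear forms $b_i$ have a common zero $p\ne0$, and evaluating \eqref{eq:recurrence} at $z=p$ would give $(\sum_ix_ip_i)^j=0$.
\end{remark}

Next we replace evaluation at $\bb$ by evaluation at points of $\C^k$. A grid would do this with $(d+1)^k$ points, which is too many. The following lemma keeps $k$ out of the exponent of $d$.

\begin{lemma}[Few generators]\label{lem:points}
Let $A\neq0$ be a commutative algebra of dimension at most $s$, let $b_1,\dots,b_k\in A$ be nilpotent, and let $d\ge1$. There are a set $X\subset\C^k$ with $|X|\le(2k)^{2k}s^2d$ and elements $\beta_\eta\in A$, $\eta\in X$, such that
\begin{equation}\label{eq:quadrature}
h(\bb)=\sum_{\eta\in X}h(\eta)\,\beta_\eta\qquad\text{for all }h\in\C[t]\text{ with }\deg h\le d.
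\end{equation}
\end{lemma}

\begin{proof}
Since the $b_i$ are nilpotent, $h\mapsto h(\bb)$ extends to a homomorphism $\cO\to A$. Its kernel $J$ is a proper ideal of colength at most $s$. Put $e=e(J)$, so that $e\le k!\,s$ by Fact~\ref{fact:lech}. It suffices to find $X$ such that every polynomial of degree at most $d$ that vanishes on $X$ lies in $J$. Indeed, the linear map $h\mapsto h(\bb)$ then factors through the restriction to $X$, which is \eqref{eq:quadrature}.

By an arc we mean a tuple $\gamma\in(\tau\C[[\tau]])^k$. We write $\ord_\gamma h$ for the order of $h(\gamma(\tau))$ in $\tau$, and $q_\gamma$ for the minimum of $\ord_\gamma$ on $J$. To each arc with $q_\gamma\le e$ attach the ideal
\[
\mathfrak a_\gamma=\{h\in\cO:\ord_\gamma h\ge kq_\gamma\}\supseteq J^k .
\]
We claim that the intersection of these ideals is contained in $J$. Let $h\notin J$. By Fact~\ref{fact:BS}, $h\notin\overline{J^k}$. By Fact~\ref{fact:rees}, there is then a divisor $F_i$ with $\ord_{F_i}h<kq_i$ and $q_i\le e$. As $Y$ is normal, it is smooth at a general point of $F_i$. Take an arc on $Y$ transversal to $F_i$ at such a point, and let $\gamma$ be its image in $\C^k$. Then $q_\gamma=q_i$ and $\ord_\gamma h=\ord_{F_i}h$, so $h\notin\mathfrak a_\gamma$. This proves the claim.

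Let $\mathfrak q$ be as in Fact~\ref{fact:reduction}. Since $\mathfrak q$ is generated by a regular sequence, $\mathfrak q^i/\mathfrak q^{i+1}$ is a free $\cO/\mathfrak q$-module of rank $\binom{i+k-1}{k-1}$. Therefore
\[
\dim\cO/J^k\le\dim\cO/\mathfrak q^k=\binom{2k-1}{k}e\le4^ke .
\]
All the $\mathfrak a_\gamma$ contain $J^k$, so at most $4^ke$ of them already have the same intersection as the whole family.

For each of these arcs, let $\tilde\gamma$ be the truncation of $\gamma$ modulo $\tau^{kq_\gamma}$. It is a polynomial curve of degree less than $ke$. Put into $X$ the points $\tilde\gamma(\tau)$ for $dke$ distinct values of $\tau\in\C$. Suppose that $\deg h\le d$ and that $h$ vanishes on $X$. Then $h(\tilde\gamma(\tau))$ has degree less than $dke$, so it is identically zero. It is congruent to $h(\gamma(\tau))$ modulo $\tau^{kq_\gamma}$, and so $h\in\mathfrak a_\gamma$. This holds for all the chosen arcs, hence $h\in J$. Finally,
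\[
|X|\le4^ke\cdot dke\le4^k\,k\,(k!)^2s^2d\le(2k)^{2k}s^2d .\qedhere
\]
\end{proof}

Together, the two lemmas give a trade-off between the number of powers and the degree of their bases.

\begin{proposition}\label{prop:tradeoff}
Let $f$ be a form of degree $d\ge1$ with $\cat(f)\le r$, and let $j,k$ satisfy \eqref{eq:jk}. Then
\[
f=\sum_{i=1}^{N}h_i^{e_i},\qquad N=O\bigl(j\,(2k)^{2k}\,r^2d^6\bigr),
\]
where $\deg h_i\le j$, $1\le e_i\le d+1$, and each $h_i$ has an ABP of size $O(j^3r^2)$.
\end{proposition}

\begin{proof}
Assume $f\ne0$. Take $A,a,\lambda$ from Lemma~\ref{lem:apolar} and $\bb,E_m$ from Lemma~\ref{lem:recurrence}. Take $X$ and $\beta_\eta$ from Lemma~\ref{lem:points}, with $s=r(d+1)$.

\paragraph{From the recurrence to rational functions.}
Put $Q_0=1$, $Q_m=-E_m$ for $1\le m\le j$, and $Q=\sum_{m=0}^jQ_m$. Expand $1/Q=\sum_{m\ge0}H_m(x,t)$ as a power series in $x$, where $H_m=\Hom_m(1/Q)$, and let $H_m=0$ for $m<0$. Like $Q_m$, the polynomial $H_m$ is homogeneous of degree $m$ in $t$.

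Consider the product $Q(x,\bb)\cdot\sum_{m\ge0}a^m$ in $A[[x]]$. Its component of degree $m\ge j$ is
\[
a^{m-j}\Bigl(a^j-\sum_{i=1}^jE_i(x,\bb)\,a^{j-i}\Bigr),
\]
which is zero by \eqref{eq:recurrence}. Hence
\[
Q(x,\bb)\sum_{m\ge0}a^m=\sum_{m=0}^{j-1}\sum_{i=0}^{m}Q_i(x,\bb)\,a^{m-i}.
\]
Dividing by $Q(x,\bb)$ and comparing components of degree $d$, we get
\[
a^d=\sum_{m=0}^{j-1}\sum_{i=0}^{m}(H_{d-m}Q_i)(x,\bb)\;a^{m-i}.
\]
Each $H_{d-m}Q_i$ has degree at most $d$ in $t$, because $i\le m$. So we may apply \eqref{eq:quadrature} to its coefficient at each monomial in $x$. Applying $\lambda$ afterwards gives
\begin{equation}\label{eq:fractions}
f=\sum_{\eta\in X}\Hom_d\Bigl(\frac{p_\eta}{q_\eta}\Bigr),
\end{equation}
where
\[
q_\eta=Q(x,\eta),\qquad p_\eta=\sum_{m=0}^{j-1}\sum_{i=0}^{m}Q_i(x,\eta)\,\lambda\bigl(\beta_\eta\,a^{m-i}\bigr).
\]
Here $q_\eta(0)=1$, $\deg q_\eta\le j$ and $\deg p_\eta<j$. The functional $\lambda$ of Lemma~\ref{lem:apolar} vanishes outside $A_d$, so only one homogeneous component of $\beta_\eta$ contributes to each term of $p_\eta$. We can thus extend the ABP of Lemma~\ref{lem:recurrence} by at most $j^2$ applications of Lemma~\ref{lem:extend}, and obtain one ABP of size $O(j^3r^2)$ that computes both $p_\eta$ and $q_\eta$.

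\paragraph{From rational functions to powers.}
Since $1-q_\eta$ has no constant term,
\[
\Hom_d\Bigl(\frac{p_\eta}{q_\eta}\Bigr)=\Hom_d\Bigl(\sum_{e=0}^{d}p_\eta\,(1-q_\eta)^e\Bigr).
\]
The sum on the right has degree less than $j(d+1)$. By interpolation, its component of degree $d$ is a linear combination of at most $j(d+1)^2$ polynomials $g\,h^e$, where $g=p_\eta(\tau x)$, $h=1-q_\eta(\tau x)$ and $0\le e\le d$.

The coefficient of $\theta$ in $(h+\theta g)^{e+1}$ is $(e+1)\,g\,h^e$. So $g\,h^e$ is a linear combination of $e+2$ powers $(h+\theta g)^{e+1}$ with $\theta\in\C$, and the scalars can be moved inside the powers. Each base $h+\theta g$ has degree at most $j$, and is computed by a rescaling of the ABP above. By \eqref{eq:fractions}, the total number of powers is at most $|X|\cdot j(d+1)^2(d+2)$, as required.
\end{proof}

\begin{remark}
For fixed $j$, condition \eqref{eq:jk} holds with $k=O(r^{1/j})$. So $f$ is a sum of $d^6\cdot r^{O(r^{1/j})}$ powers of polynomials of degree at most $j$.
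\end{remark}

We can now prove the three theorems. In the first two we use only $\cat(f)\le r$, which follows from \eqref{eq:cat}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
\kappa=\Bigl\lceil\frac{\log r}{\epsilon\log\log r}\Bigr\rceil,\qquad k=\kappa+1,\qquad j=\bigl\lceil\kappa(\log r)^\epsilon\bigr\rceil .
\]
Then
\[
\binom{j+k-1}{j}=\binom{j+\kappa}{\kappa}\ge\Bigl(1+\frac j\kappa\Bigr)^{\kappa}>(\log r)^{\epsilon\kappa}\ge r,
\]
so \eqref{eq:jk} holds. For fixed $\epsilon$ we have $j=O((\log r)^{1+\epsilon})$ and $k\log(2k)=O(\log r)$, so $(2k)^{2k}=r^{O(1)}$. Apply Proposition~\ref{prop:tradeoff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
For items 1 and 2, use Theorem~\ref{thm:main} with $\epsilon=1$. Each homogeneous component of $h_i$ is an entry of a product of at most $j=O(\log^2r)$ matrices of linear forms, of size $S=r^{O(1)}$. Multiplying the matrices along a balanced binary tree computes $h_i$ by a circuit of size $\poly(n,r)$ and depth $O(\log j)=O(\log\log r)$. Unfolding this circuit gives a formula of size $n\,S^{O(\log j)}=n\,r^{O(\log\log r)}$. The power $h_i^{e_i}$ takes one product gate of fan-in at most $d+1$, and the sum over $i$ takes one sum gate.

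For item 3, use Proposition~\ref{prop:tradeoff} with $j=k-1=\lceil\log r\rceil+1$. This is allowed because $\binom{2j}{j}\ge2^j>r$. It gives $N\le d^6r^{O(\log\log r)}$ and ABPs of size $S=r^{O(1)}$. For fixed $\Delta$ we have $\log\log r=O((\log r)^{1/\Delta})$, so it suffices to compute a single power $h^e$ within the stated size. We follow the method of \cite{GKKS16}.

Let $m=\lceil j^{1/\Delta}\rceil$. Cut each matrix product into at most $m$ blocks of at most $m^{\Delta-1}$ matrices. By cutting the blocks further in the same way, every entry of a block has a formula of product-depth at most $\Delta-1$ and size $n\,S^{O(m)}$. The polynomial $h$ is a sum of at most $(j+1)S^m$ products, each of at most $m$ such entries or constants. By polarization, a product of $m'\le m$ polynomials is a sum of at most $2^{m'}$ $m'$-th powers of linear combinations of them. Thus
\[
h=\sum_{u=1}^{M}g_u^{m_u},\qquad M\le(j+1)(2S)^m,\qquad m_u\le m,
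\]
where each $g_u$ has a formula of product-depth at most $\Delta-1$ and size $n\,S^{O(m)}$.

Now use Saxena's duality \cite{Sax08}: $h^e/e!$ is the coefficient of $\theta^e$ in
\[
\prod_{u=1}^{M}\ \sum_{i=0}^{e}\frac{\theta^i\,g_u^{\,i\,m_u}}{i!}.
\]
Hence $h^e$ is a linear combination of $Me+1$ values of this product. For fixed $\theta$, the $u$-th factor is a univariate polynomial in $g_u$ of degree at most $me$. Over $\C$ it is a constant times a product of terms $g_u-c$. So $h^e$ has a formula of product-depth $\Delta$ and size $\poly(n,d)\cdot r^{O(m)}$. When $\Delta=1$, the $g_u$ are affine and this formula is a $\Sigma\Pi\Sigma$ circuit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roabp}]
A commutative ROABP computes $f=\lambda\bigl(M_1(x_1)\cdots M_n(x_n)\bigr)$. Here $\lambda$ is a linear functional on $w\times w$ matrices, and the $M_i$ are univariate matrix polynomials of degree at most $\delta$ whose coefficients all commute. Let $B$ be the unital algebra generated by these coefficients. It is commutative, and $\dim B\le w^2$.

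The product $\prod_i(M_i+\theta)$ has degree $n$ in $\theta$, and for all but finitely many $\theta\in\C$ every $M_i(0)+\theta$ is invertible in $B$. By interpolation in $\theta$, at the cost of a factor $n+1$, we may assume that every $M_i(0)$ is invertible. Absorbing these constants into $\lambda$, we may assume that $M_i(0)=1$.

Let $D=n\delta$, and let $z(x)\in B[x]$ be the truncation to degree $D$ of the power series $\sum_i\log M_i(x_i)$. It has no constant term, and each of its coordinates is a sum of univariate polynomials of degree at most $D$. Since $B$ is commutative and $\deg f\le D$, the polynomial $f$ is the part of degree at most $D$ of
\[
\sum_{m=0}^{D}F_m(z(x)),\qquad\text{where }F_m(z)=\frac{\lambda(z^m)}{m!}\quad\text{for }z\in B .
\]
Every partial derivative of $F_m$ of order $l\le m$ has the form $z\mapsto\lambda(b\,z^{m-l})$ for some $b\in B$. So $\cat(F_m)\le w^2$, and items 1 and 2 of Theorem~\ref{thm:circuits} apply to $F_m$ with $r=w^2$. Substituting $z(x)$ and extracting the part of degree at most $D$ by interpolation multiplies the size by $\poly(n,\delta,w)$ and adds a constant to the depth.
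\end{proof}

\end{document}
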